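\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title{Fooling Polynomial Threshold Functions of Gaussians\\ One Degree at a Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\textrm{Pr}}
\newcommand{\sgn}{\textrm{sgn}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{defn}{Definition}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Kane's theorem that polynomial threshold functions of Gaussians of any fixed degree admit a pseudorandom generator with seed length subpolynomial in the inverse error. An induction on the degree, using Cauchy--Schwarz and Taylor's theorem, replaces the structure theory of the original proof. The same argument makes the seed length polylogarithmic.
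\end{abstract}

\section{Introduction}

A degree-$d$ \emph{polynomial threshold function} (PTF) on $\R^n$ is a function $f=\sgn\circ p$, where $p$ is a real polynomial of degree at most $d$. A \emph{pseudorandom generator} (PRG) for these functions, with seed length $s$ and error $\epsilon$, is a random vector $Y\in\R^n$ determined by $s$ uniform bits such that
$$
\left|\E[f(Y)]-\E[f(X)]\right|\leq\epsilon
$$
for every degree-$d$ PTF $f$, where $X$ is a standard Gaussian in $\R^n$. It is \emph{explicit} if $Y$ can be computed from the bits, to any prescribed precision, in polynomial time.

Kane \cite{subpoly} constructed, for all $d$ and $k$, an explicit generator with seed length $O_{d,k}(\log(n)\epsilon^{-1})$ and error $O_{d,k}(\epsilon^k)$. Equivalently, error $\epsilon$ can be achieved with seed length $O_{c,d}(\log(n)\epsilon^{-c})$ for any $c>0$. The purpose of this paper is to prove this theorem more simply. At no extra cost, the proof gives error $\epsilon$ with seed length
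$$
O_d\left(\log(1/\epsilon)^{2^d+1}\log(n/\epsilon)\right).
$$

\subsection{Previous Work}

Limited independence by itself cannot give such bounds. The amount of independence needed to fool all degree-$d$ PTFs is $d^2\epsilon^{-2}$ up to logarithmic factors, the upper bound being a recent result of Diakonikolas and Kane \cite{DK}. The generators in Table \ref{seedTable} instead add up several independent pseudorandom vectors.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|l|}
\hline
Paper & Degree & Seed length\\
\hline
Kane \cite{GPRG} & $d$ & $2^{O_c(d)}\log(n)\epsilon^{-4-c}$\\
Kane \cite{DD} & $d$ & $O_{c,d}(\log(n)\epsilon^{-2-c})$\\
Kane \cite{subpoly} & $d$ & $O_{c,d}(\log(n)\epsilon^{-c})$\\
Kane \cite{deg2} & $2$ & $O(\log(1/\epsilon)^6\log(n)\log\log(n/\epsilon))$\\
O'Donnell, Servedio, Tan, Kane \cite{OSTK}; Kelley, Meka \cite{KM} & $d$ & $(d/\epsilon)^{O(1)}\log(n)$\\
Theorem \ref{mainThm} below & $d$ & $O_d(\log(1/\epsilon)^{2^d+1}\log(n/\epsilon))$\\
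\hline
\end{tabular}
\caption{Generators for PTFs of Gaussians.}\label{seedTable}
\end{table}

The proof in \cite{subpoly} uses the structure theory of \cite{DD} to approximate $p$ by a function of a non-singular set of polynomials. It shows that these become nearly linear after a random restriction, and treats nearly linear maps by a nonlinear change of variables. None of these steps is needed here. The analyses in \cite{OSTK,KM} also avoid decompositions, and are far better than ours when $d$ grows, but their seed length is polynomial in $1/\epsilon$. To our knowledge, \cite{subpoly} contains the only earlier proof of a subpolynomial bound for $d\geq3$, and no polylogarithmic bound was known in that range.

Several of our ingredients are borrowed. The generator is that of \cite{subpoly}, with different parameters and a different final coefficient. The hybrid argument and the discretization in Section \ref{PRGSec} also follow that paper. The idea of inducting on the degree, by using Cauchy--Schwarz to difference a polynomial phase, comes from Viola's proof \cite{Viola} that a sum of $d$ small-bias generators fools degree-$d$ polynomials over a finite field. That proof builds on \cite{BV,Lovett}, and the differencing goes back to Weyl. Characteristic functions were used to fool halfspaces in \cite{GKM}, and test functions carrying a polynomial factor appear in \cite{deg2}. Our contribution is Proposition \ref{stepProp}, a Gaussian substitute for Viola's inductive step.

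\subsection{Outline of Paper}

Section \ref{BackSec} fixes notation and states the standard facts that we use.

Section \ref{DegreeSec} contains the main argument. We test a random vector $W$ against functions $F=qe^{ip}$, where $p$ and $q$ are polynomials, and study
$$
\varphi(\theta)=\E[F(W\sin\theta+X\cos\theta)].
$$
If $W$ has the right low order moments, then the first $k$ derivatives of $\varphi$ vanish at $0$. To show that $\varphi$ is nearly constant, it remains to bound $\varphi^{(k)}(\theta)$ for small $\theta$. Averaging over $X$ first, we write this derivative as $\E[H(W)]$ and bound its square by $\E[|H(W)|^2]$. Expanding $|H(w)|^2$ with two copies of $X$ produces the phase
$$
p(w\sin\theta+X\cos\theta)-p(w\sin\theta+X'\cos\theta),
$$
which has degree only $d-1$ in $w$. So if $W$ already fools phases of degree $d-1$, we may replace it by a Gaussian, and then the Hermite expansion gives a bound that does not depend on $p$. Thus each addition of Gaussian noise gains one degree.

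In Section \ref{PRGSec} we replace the Gaussian noise by further pseudorandom vectors, pass from phases to threshold functions, and count the random bits.

\section{Background}\label{BackSec}

\subsection{Notation}

The constant in $O_a(\cdot)$ depends only on $a$. We assume that $n\geq2$. The letters $X,X',Z$ denote standard Gaussian vectors, independent of each other and of everything else. The polynomial $p$ is always real, while other polynomials may be complex. The value of $\sgn(0)$ may be either $1$ or $-1$. For a function $g$ of any number of variables, $|g|_t$ is its $L^t$ norm under the standard Gaussian measure.

\begin{defn}
A random vector is a \emph{$k$-design} if it gives every polynomial of degree at most $k$ the same expectation as a standard Gaussian does.
\end{defn}

If $Y_1,\ldots,Y_r$ are independent $k$-designs, then so is their concatenation, as one checks on monomials. In particular $\sum_j a_jY_j$ is a $k$-design whenever $\sum_j a_j^2=1$.

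\subsection{Polynomials of Gaussians}

We use two classical inequalities.

\begin{lem}[Carbery and Wright \cite{CW}]\label{CWLem}
If $p\neq0$ has degree at most $d$ and $\tau>0$, then $\pr(|p(X)|\leq\tau|p|_2)=O(d\tau^{1/d})$.
\end{lem}

\begin{lem}[Hypercontractivity \cite{Nelson}]\label{hyperLem}
If $g$ is a real polynomial of degree at most $a$, then $|g|_4\leq3^{a/2}|g|_2$.
\end{lem}

Lemma \ref{hyperLem} extends to complex $g$, since $|g|_4^2\leq|\mathrm{Re}\,g|_4^2+|\mathrm{Im}\,g|_4^2$. By Cauchy--Schwarz, polynomials $g,h$ of degrees at most $a,b$ therefore satisfy
\begin{equation}\label{productEqn}
|gh|_2\leq3^{(a+b)/2}|g|_2|h|_2.
\end{equation}

\subsection{Orthogonal Polynomials}

Each $F\in L^2$ is an orthogonal sum $\sum_{j\geq0}F^{[j]}$, where $F^{[j]}$ is a combination of Hermite polynomials of degree exactly $j$. For $|\gamma|\leq1$, the following identity holds in $L^2$ (see \cite[Chapter 11]{OD}):
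\begin{equation}\label{noiseEqn}
\E\left[F\left(\gamma w+\sqrt{1-\gamma^2}X\right)\right]=\sum_{j\geq0}\gamma^jF^{[j]}(w).
\end{equation}

\begin{lem}\label{CauchyLem}
Let $F\in L^2$ and $G_\theta(w)=\E[F(w\sin\theta+X\cos\theta)]$. For $|\theta|\leq1/4$, the map $\theta\mapsto G_\theta$ is smooth with values in $L^2$, and $|\partial_\theta^kG_\theta|_2\leq k!\,2^k|F|_2$.
\end{lem}
\begin{proof}
For complex $z$ with $|z|\leq4/5$ we have $|\sin z|\leq\sinh(4/5)<1$. On this disc, $\sum_j(\sin z)^jF^{[j]}$ is therefore a holomorphic $L^2$-valued function of norm at most $|F|_2$. By (\ref{noiseEqn}) it equals $G_\theta$ at real $z=\theta$. Apply Cauchy's estimate on the circle of radius $1/2$ about $\theta$.
\end{proof}

\section{Raising the Degree}\label{DegreeSec}

We will induct on the following property.

\begin{defn}
A random vector $W\in\R^n$ is \emph{$(d,k)$-good} if it is a $2k$-design and, for every $F=qe^{ip}$ with $\deg p\leq d$ and $\deg q\leq k$,
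$$
\left|\E[F(W)]-\E[F(X)]\right|\leq2^{-k}|q|_2(1+|p|_2).
$$
\end{defn}

The property becomes stronger as $k$ increases. Every $2k$-design is $(0,k)$-good, because for constant $p$ the left side is zero. The inductive step is as follows.

\begin{prop}\label{stepProp}
Let $d,k\geq1$. If $W$ is $(d-1,20dk^2)$-good, then $\frac1{10}W+\sqrt{1-\frac1{100}}\,X$ is $(d,k)$-good.
\end{prop}

We first record that differentiating $F$ along a rotation changes only its polynomial factor, and that the new factor has norm bounded independently of $n$. A crude bound is enough.

\begin{lem}\label{derivLem}
Let $d,k\geq1$ and $m=k(d+1)$, and let $F=qe^{ip}$ with $\deg p\leq d$ and $\deg q\leq k$. For $0\leq j\leq k$ we have
$$
\partial_\theta^j\,F(w\sin\theta+x\cos\theta)=Q_{j,\theta}(w,x)\,e^{ip(w\sin\theta+x\cos\theta)},
$$
where $Q_{j,\theta}$ is a polynomial of degree at most $m$, with coefficients continuous in $\theta$, and
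$$
|Q_{j,\theta}|_2\leq\left(4^m(1+|p|_2)\right)^j|q|_2.
$$
\end{lem}
\begin{proof}
Put $u=w\sin\theta+x\cos\theta$ and $v=w\cos\theta-x\sin\theta$. For each $\theta$ the map $(w,x)\mapsto(u,v)$ is orthogonal, so it preserves degrees and norms. Moreover $\partial_\theta\,g(u,v)=(Rg)(u,v)$, where $R=v\cdot\nabla_u-u\cdot\nabla_v$. The operator $R$ does not increase degrees. If $g$ has degree $a$, then $g(u,v)=\sum_{|r|\leq a}e^{ir\theta}g_r(w,x)$ for some polynomials $g_r$. Averaging squared norms over $\theta\in[0,2\pi]$ gives
$$
|Rg|_2^2=\sum_{|r|\leq a}r^2|g_r|_2^2\leq a^2\sum_{|r|\leq a}|g_r|_2^2=a^2|g|_2^2.
$$

Regard $p$ and $q$ as polynomials in $(u,v)$ that depend only on $u$. By the product rule, $Q_{j,\theta}(w,x)=Q_j(u,v)$, where $Q_0=q$ and $Q_{j+1}=RQ_j+iQ_j\cdot Rp$. Hence $\deg Q_j\leq k+jd$. For $j<k$, the bound on $R$ together with (\ref{productEqn}) gives
$$
|Q_{j+1}|_2\leq\left(m+3^{m/2}d|p|_2\right)|Q_j|_2\leq4^m(1+|p|_2)|Q_j|_2.\qedhere
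$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{stepProp}]
Let $m=k(d+1)$ and $K=20dk^2$, so that $K\geq10km$. Each vector $W\sin\theta+X\cos\theta$ is a $2K$-design, and so a $2k$-design. Take $F=qe^{ip}$ as in Lemma \ref{derivLem}, scaled so that $|q|_2=1$, and let
$$
\varphi(\theta)=\E[F(W\sin\theta+X\cos\theta)],\qquad\theta_0=\arcsin(1/10)<1/8.
$$
We must show that $|\varphi(\theta_0)-\varphi(0)|\leq2^{-k}(1+|p|_2)$. The design property gives $|\varphi|\leq|q|_2=1$, so the claim is trivial if $1+|p|_2\geq2^m$. We therefore assume that $1+|p|_2\leq2^m$. By Lemma \ref{derivLem} and the finiteness of the moments of $W$, we may differentiate $k$ times under the expectation.

For $1\leq j\leq k$ we have $\varphi^{(j)}(0)=\E[Q_{j,0}(W,X)e^{ip(X)}]$. For fixed $X$, the integrand is a polynomial in $W$ of degree at most $m$, so the expectation is unchanged if $W$ is replaced by a Gaussian. That replacement makes $\varphi$ constant. Hence
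\begin{equation}\label{vanishEqn}
\varphi'(0)=\cdots=\varphi^{(k)}(0)=0.
\end{equation}

Now fix $\theta\in[0,\theta_0]$ and write $Q=Q_{k,\theta}$, so that $|Q|_2\leq8^{km}$. Then $\varphi^{(k)}(\theta)=\E[H(W)]$, where
$$
H(w)=\partial_\theta^k\,\E[F(w\sin\theta+X\cos\theta)]=\E\left[Q(w,X)e^{ip(w\sin\theta+X\cos\theta)}\right].
$$
Pointwise and $L^2$ derivatives agree almost everywhere when both exist. Since $|F|_2=1$, Lemma \ref{CauchyLem} thus gives
\begin{equation}\label{gaussEqn}
\E[|H(Z)|^2]\leq(k!\,2^k)^2.
\end{equation}
To transfer this bound to $W$, write $|H(w)|^2=\E[A(w,X,X')e^{iB(w,X,X')}]$ with
\begin{align*}
A(w,x,x')&=Q(w,x)\overline{Q(w,x')},\\
B(w,x,x')&=p(w\sin\theta+x\cos\theta)-p(w\sin\theta+x'\cos\theta).
\end{align*}
As polynomials in $3n$ variables, these satisfy $|A|_2\leq3^m8^{2km}$, by (\ref{productEqn}), and $|B|_2\leq2|p|_2$. For fixed $x$ and $x'$, the degree of $A$ in $w$ is at most $2m\leq K$. The degree of $B$ in $w$ is at most $d-1$, because the terms of degree $d$ cancel. We may therefore apply the hypothesis on $W$ for each value of $(X,X')$, and then Cauchy--Schwarz over $(X,X')$, to get
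\begin{align*}
\left|\E[|H(W)|^2]-\E[|H(Z)|^2]\right|
&\leq2^{-K}\,\E\Big[|A(\cdot,X,X')|_2\,\big(1+|B(\cdot,X,X')|_2\big)\Big]\\
&\leq2^{-K}|A|_2(1+|B|_2)\\
&\leq2^{-10km}\cdot3^m8^{2km}\cdot2^{m+1}\leq1.
\end{align*}
Combined with (\ref{gaussEqn}), this shows that
$$
|\varphi^{(k)}(\theta)|\leq\E[|H(W)|^2]^{1/2}\leq2\cdot k!\,2^k
$$
throughout $[0,\theta_0]$. By (\ref{vanishEqn}) and Taylor's theorem, $|\varphi(\theta_0)-\varphi(0)|\leq2(2\theta_0)^k\leq2\cdot4^{-k}\leq2^{-k}$.
\end{proof}

Applying Proposition \ref{stepProp} $d$ times gives the following.

\begin{prop}\label{oneStepProp}
Let $d,k\geq1$ and $\rho=10^{-d}$. If $Y$ is a $(20dk)^{2^d}$-design, then $\rho Y+\sqrt{1-\rho^2}X$ is $(d,k)$-good.
\end{prop}
\begin{proof}
For $0\leq j\leq d$, let $k_j=(20dk)^{2^{d-j}}/(20d)$ and $W_j=10^{-j}Y+\sqrt{1-100^{-j}}X$. Then $k_d=k$ and $k_{j-1}=20dk_j^2\geq20jk_j^2$. The vector $W_0=Y$ is a $2k_0$-design, so it is $(0,k_0)$-good. For $j\geq1$, $W_j$ has the same distribution as $\frac1{10}W_{j-1}+\sqrt{1-\frac1{100}}\,X'$. By Proposition \ref{stepProp} and induction, $W_j$ is $(j,k_j)$-good for every $j$.
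\end{proof}

\section{The PRG}\label{PRGSec}

Fix integers $d\geq1$ and $k\geq4$, and set
$$
\rho=10^{-d},\qquad\sigma=\sqrt{1-\rho^2},\qquad\ell=2\cdot100^dk,\qquad K=(20dk)^{2^d}.
$$
Let $Y_0,\ldots,Y_\ell$ be independent $K$-designs, and define
\begin{equation}\label{genEqn}
Y=\sum_{j=0}^{\ell-1}\rho\sigma^jY_j+\sigma^\ell Y_\ell.
\end{equation}
We show first that $Y$ fools phases, and then that it fools threshold functions.

\begin{prop}\label{phaseProp}
If $\deg p\leq d$, then $\left|\E[e^{ip(Y)}]-\E[e^{ip(X)}]\right|=O_d(k2^{-k})(1+|p|_2)$.
\end{prop}
\begin{proof}
For $0\leq j\leq\ell$, let $S_j=\sum_{r<j}\rho\sigma^rY_r$ and $V_j=S_j+\sigma^jX$. The squares of the coefficients in $V_j$ sum to $1$, so $V_j$ is a $K$-design. Note that $V_0=X$ and $V_{j+1}=S_j+\sigma^j(\rho Y_j+\sigma X)$. Condition on $S_j$, and apply Proposition \ref{oneStepProp} with $q=1$ to the polynomial $p_j(x)=p(S_j+\sigma^jx)$. Since $\E[|p_j|_2^2]=\E[p(V_j)^2]=|p|_2^2$, we obtain
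$$
\left|\E[e^{ip(V_{j+1})}]-\E[e^{ip(V_j)}]\right|\leq2^{-k}\E[1+|p_j|_2]\leq2^{-k}(1+|p|_2).
$$

It remains to compare $V_\ell$ with $Y=S_\ell+\sigma^\ell Y_\ell$. Since $K\geq2d$, we may compute $\E[(p(V_\ell)-p(Y))^2]$ as though all the $Y_j$ were Gaussian. In that case $V_\ell$ and $Y$ are standard Gaussians with correlation $\gamma=1-\sigma^{2\ell}$, and (\ref{noiseEqn}) gives
$$
\E[(p(V_\ell)-p(Y))^2]=2\sum_{j\leq d}(1-\gamma^j)|p^{[j]}|_2^2\leq2d\sigma^{2\ell}|p|_2^2.
$$
Now $\sigma^\ell\leq e^{-\rho^2\ell/2}=e^{-k}$, and $t\mapsto e^{it}$ is $1$-Lipschitz. The total error is thus at most $(\ell2^{-k}+\sqrt{2d}\,e^{-k})(1+|p|_2)$.
\end{proof}

The next step is the usual smoothing argument for characteristic functions.

\begin{prop}\label{PTFProp}
If $f$ is a degree-$d$ PTF, then $\left|\E[f(Y)]-\E[f(X)]\right|=O_d(k2^{-k/(4d)})$.
\end{prop}
\begin{proof}
We may assume that $f=\sgn\circ p$ with $|p|_2=1$. Let $\tau=2^{-k/4}\leq1/2$, and fix a smooth probability density $\kappa$ supported in $[-1,1]$. Let $\psi$ be the convolution of the indicator function of $[2\tau,1/\tau]$ with $\tau^{-1}\kappa(\cdot/\tau)$. Then $0\leq\psi\leq1$, and $\psi(y)=0$ for $y\leq0$, while $\psi(y)=1$ for $3\tau\leq y\leq1/(2\tau)$. The Fourier transforms satisfy $|\hat\psi(t)|\leq\tau^{-1}|\hat\kappa(\tau t)|$, and $\hat\kappa$ decays rapidly. By Fourier inversion and Proposition \ref{phaseProp} applied to the polynomials $tp$,
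$$
\left|\E[\psi(p(Y))]-\E[\psi(p(X))]\right|\leq O_d(k\tau^4)\int_\R|\hat\psi(t)|(1+|t|)\,dt=O_d(k\tau^4\cdot\tau^{-3}).
$$
Using Lemma \ref{CWLem} and Chebyshev's inequality, we deduce that
\begin{align*}
\pr(p(Y)>0)&\geq\E[\psi(p(X))]-O_d(k\tau)\\
&\geq\pr(p(X)\geq0)-\pr(|p(X)|\leq3\tau)-\pr(|p(X)|\geq1/(2\tau))-O_d(k\tau)\\
&\geq\pr(p(X)\geq0)-O_d(k\tau^{1/d}).
\end{align*}
Hence $\pr(f(Y)=1)\geq\pr(f(X)=1)-O_d(k\tau^{1/d})$. The same argument for $-p$ gives this inequality for the value $-1$, and the two together prove the claim.
\end{proof}

All that is left is to generate the designs from few bits.

\begin{thm}\label{mainThm}
Let $d\geq1$ and $0<\epsilon\leq1/2$. There is an explicit PRG for degree-$d$ PTFs in $n$ variables with error $\epsilon$ and seed length $O_d\left(\log(1/\epsilon)^{2^d+1}\log(n/\epsilon)\right)$.
\end{thm}
\begin{proof}
Choose $k=O_d(\log(1/\epsilon))$ so that the error in Proposition \ref{PTFProp} is at most $\epsilon/2$. Let $b$ be the least integer with $2^b\geq8(\ell+1)nK/\epsilon$, so that $b=O_d(\log(n/\epsilon))$.

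Gauss--Hermite quadrature \cite[\S3.4]{Szego} provides a probability distribution $\mu$ on the $K$ roots of the $K$th Hermite polynomial whose moments of order at most $2K-1$ are those of a standard Gaussian. Its points and weights can be computed efficiently to any precision. Round the weights to multiples of $2^{-b}$ to get a distribution $\mu'$ within statistical distance $2K2^{-b}$ of $\mu$. A sample from $\mu'$ is a function of $b$ uniform bits. Evaluating a random polynomial of degree less than $K$ over $\mathbb{F}_{2^b}$ at $n$ distinct points therefore yields, from $Kb$ bits, a vector whose coordinates are $K$-wise independent with law $\mu'$. Take independent copies $Y_0',\ldots,Y_\ell'$ of this vector, and let $Y'$ be their combination as in (\ref{genEqn}). This is the generator. Its seed length is $(\ell+1)Kb=O_d(k^{2^d+1}\log(n/\epsilon))$.

For the analysis, fix an optimal coupling of $\mu'$ with $\mu$, and use it to resample each coordinate of each $Y_j'$ independently. The resulting vectors $Y_j$ are independent and have $K$-wise independent coordinates with law $\mu$, so they are $K$-designs. The probability that any coordinate changes is at most $2(\ell+1)nK2^{-b}\leq\epsilon/4$. Hence $|\E[f(Y')]-\E[f(Y)]|\leq\epsilon/2$ for every PTF $f$, and Proposition \ref{PTFProp} finishes the proof.
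\end{proof}

In particular we recover the main theorem of \cite{subpoly} and its corollary.

\begin{cor}[Kane]
Let $d,k$ be positive integers and let $c,\epsilon>0$. Degree-$d$ PTFs in $n$ variables have an explicit PRG with seed length $O_{d,k}(\log(n)\epsilon^{-1})$ and error $O_{d,k}(\epsilon^k)$. They also have one with seed length $O_{c,d}(\log(n)\epsilon^{-c})$ and error $\epsilon$.
\end{cor}
\begin{proof}
We may assume that $\epsilon\leq1/2$. Apply Theorem \ref{mainThm} with error $\epsilon^k$ and with error $\epsilon$, respectively. In both cases the seed length is $\log(n)\log(1/\epsilon)^{2^d+2}$ times a constant depending only on $d$ and $k$ (only on $d$ in the second case). Finally, $\log(1/\epsilon)^{2^d+2}=O_{c,d}(\epsilon^{-c})$ for every $c>0$.
\end{proof}

\end{document}
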